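\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\En}{\mathcal E}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dv}{\operatorname{div}}

\title{A mass gap for the sine-Gordon model\\ below the free fermion point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the sine-Gordon model in the plane, with no mass term, has exponentially decaying correlations for every $b^2\in(0,4\pi)$ and every positive coupling. Equivalently, the two-component plasma exhibits Debye screening at every temperature above collapse. We also show that the screening is perfect, so that the field itself is localized and massive. The proof obtains each inverse temperature $\beta\in(0,2)$ from a fine mixture of the solvable values $2$ and $0$.
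\end{abstract}

\tableofcontents

\section{Introduction}

The two-component plasma at inverse temperature $\beta$ gives to a family of charges $q_i=\pm1$, located at points $x_i$ of the plane, the weight
\begin{equation}\label{W}
W=1_{\{\sum q_i=0\}}\prod_{i<j}|x_i-x_j|^{\beta q_iq_j}.
\end{equation}
Opposite charges collapse if $\beta\ge2$. For $\beta<2$ the gas with activity $z>0$ is well defined. It is another description of the Euclidean sine-Gordon field, whose formal density is
\[
\exp\Big(-\frac1{2b^2}\int|\nabla\varphi|^2+2z\int:\!\cos\varphi\!:\Big),\qquad b^2=2\pi\beta .
\]
Fr\"ohlich \cite{F} and Fr\"ohlich and Park \cite{FP} constructed this model in infinite volume for all $b^2<4\pi$.

The density has no mass term, and the interaction in \eqref{W} grows with the distance. Nevertheless, correlations are expected to decay exponentially for all $b^2<8\pi$ and $z>0$. This is called Debye screening for the gas, and mass generation for the field. There is even an exact prediction for the mass \cite{Z}. The problem is not perturbative in $z$, which can be removed by scaling.

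To our knowledge, exponential decay has been proved in two cases only.
\begin{itemize}
\item For small $\beta$, the cluster expansions of Brydges and Federbush \cite{B,BF} were adapted to the plane by Yang \cite{Y}.
\item At $b^2=4\pi$, the model is equivalent to massive free fermions \cite{Col,CJ}. This was made rigorous by Bauerschmidt and Webb \cite{BW}, to whom we refer for a discussion of the conjecture.
\end{itemize}
At low temperature screening fails for the lattice gas \cite{FS}. For the related one-component plasma, a fluid phase was recently shown to exist in \cite{BL}.

We prove here the conjecture on the whole interval $0<b^2<4\pi$, which is the full range where the gas of point charges exists. The range $4\pi<b^2<8\pi$ is out of reach of our method.

Our starting point is the way in which Allez and Guionnet \cite{AG} build $\beta$-ensembles for $\beta\in[0,2]$. They switch at high frequency between a matrix dynamics with $\beta=2$ and a dynamics with $\beta=0$, and an intermediate value emerges in the limit. We perform the switching in space instead of time. We scatter in the determinantal gas ($\beta=2$) many small conducting discs, inside which the effective coupling is $0$. If they occupy a fraction $p$ of the area, in the arrangement of Hashin and Shtrikman \cite{HS}, the charges interact in the limit with
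\[
\beta=2\,\frac{1-p}{1+p}.
\]
A conductor can itself be made of particles of the determinantal gas. Hence the location of the zeros of the determinantal partition function is inherited by every $\beta<2$.

Passing from zero-free regions to clustering is an old idea \cite{PL}. It usually requires a value of the activity at which an expansion converges, and there is none here. We use the zeros differently: they bound the three-point function by a product of square roots of two-point functions. This closes the BBGKY hierarchy, for which we refer to \cite{M}, into an inequality that forces exponential decay.

\section{Statement of the results}

Throughout, $0<\beta<2$. A charge is a pair $\xi=(x,q)\in\C\times\{\pm1\}$. We write $q_\xi$ for its sign and $d\xi$ for the product of the Lebesgue and counting measures. The charges of a family have distinct positions, and $W(\emptyset)=1$.

\begin{definition}
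For a bounded Borel set $\Lambda$ and a family $\boldsymbol\xi$ of $k$ charges, let
\[
Z_\Lambda(\boldsymbol\xi)=\sum_{n\ge0}\frac{z^n}{n!}\int_{(\Lambda\times\{\pm1\})^n}W(\boldsymbol\xi,\boldsymbol\eta)\,d\boldsymbol\eta,\qquad
\rho_\Lambda(\boldsymbol\xi)=z^k\,\frac{Z_\Lambda(\boldsymbol\xi)}{Z_\Lambda},
\]
where $Z_\Lambda=Z_\Lambda(\emptyset)$. We denote by $\P_\Lambda$ the law of the gas in $\Lambda$, whose correlation functions are the $\rho_\Lambda$.
\end{definition}

For the field, $z^{-k}\rho_\Lambda(\boldsymbol\xi)$ is the Schwinger function $\langle\prod_j:\!e^{iq_j\varphi(x_j)}\!:\rangle_\Lambda$, see \cite{F}. For a signed measure $\gamma$, set
\[
U^\gamma(x)=\int\log|x-y|\,d\gamma(y),\qquad \En(\gamma,\gamma')=-\int U^\gamma d\gamma',\qquad \En(\gamma)=\En(\gamma,\gamma).
\]
If $\gamma$ has mass zero, then $\En(\gamma)=\frac1{2\pi}\int|\nabla U^\gamma|^2$. For $\mu\in C_c^\infty(\C)$ with $\int\mu=0$, the variance of $\int\varphi\mu$ is
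\begin{equation}\label{CL}
\mathcal V_\Lambda(\mu)=\beta\,\En(\mu)-\beta^2\Var_\Lambda\Big(\sum_iq_iU^\mu(x_i)\Big).
\end{equation}

The next statement is essentially that of \cite{FP}. We include a proof because we need some of its estimates.

\begin{proposition}\label{limit}
As $\Lambda$ increases to $\C$ along discs, $\rho_\Lambda$ increases to a limit $\rho$. The law $\P_\Lambda$ converges, in total variation on each bounded set, to a law $\P$ with correlation functions $\rho$. This law is invariant under isometries and charge conjugation, and $\varrho:=\rho(\xi)$ is a constant in $(0,\infty)$.
\end{proposition}

The truncated functions are defined by $\kappa(\xi,\eta)=\rho(\xi,\eta)-\rho(\xi)\rho(\eta)$ and
\[
\rho(\xi,\eta,\omega)=\kappa(\xi,\eta,\omega)+\rho(\xi)\kappa(\eta,\omega)+\rho(\eta)\kappa(\xi,\omega)+\rho(\omega)\kappa(\xi,\eta)+\rho(\xi)\rho(\eta)\rho(\omega).
\]
We set
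\[
h_{+-}(x)=\kappa\big((0,1),(x,-1)\big),\qquad h_{++}(x)=-\kappa\big((0,1),(x,1)\big),\qquad h=h_{+-}+h_{++}.
\]
Thus $-h/\varrho$ is the mean charge density around a positive charge. The natural length is $\ell=z^{-2/(4-\beta)}$.

\begin{theorem}\label{main}
For every $\beta\in(0,2)$ there exist $m,C>0$ such that, for all $z>0$:
\begin{enumerate}
\item $h_{+-},h_{++}\ge0$, $\int h=\varrho$, and $h(x)\le C\ell^{-4}e^{-m|x|/\ell}$ for almost all $|x|\ge\ell$.
\item If $A,B$ are disjoint Borel sets, $A$ is bounded, and $F,G$ are bounded measurable functions of the configurations in $A$ and $B$ respectively, then under $\P$
\[
|\Cov(F,G)|\le C\,\|F\|_\infty\|G\|_\infty\,\ell^{-2}|A|\,e^{-m\operatorname{dist}(A,B)/\ell}.
\]
\end{enumerate}
\end{theorem}

For the sine-Gordon model we obtain the following.

\begin{theorem}\label{field}
For every $b^2=2\pi\beta\in(0,4\pi)$ there exist $m,C>0$ such that, for all $z>0$:
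\begin{enumerate}
\item For all bounded compactly supported functions $f,g$ of $k$ and $k'$ charges,
\[
\iint f(\boldsymbol\xi)\,g(\boldsymbol\eta-u)\,\big[\rho(\boldsymbol\xi,\boldsymbol\eta)-\rho(\boldsymbol\xi)\rho(\boldsymbol\eta)\big]\,d\boldsymbol\xi\,d\boldsymbol\eta=O(e^{-m|u|/\ell})
\]
as the translation $u$ goes to infinity.
\item The Stillinger--Lovett condition $\int|x|^2h(x)\,dx=1/(\pi\beta)$ holds.
\item There is an integrable function $\mathcal G\ge0$, with $\mathcal G(x)\le Ce^{-m|x|/\ell}$ for $|x|\ge\ell$, such that for all $\mu\in C_c^\infty(\C)$ of integral zero
\[
\lim_{\Lambda\uparrow\C}\mathcal V_\Lambda(\mu)=\iint\mathcal G(x-y)\mu(x)\mu(y)\,dx\,dy .
\]
\end{enumerate}
\end{theorem}

The first point is the Euclidean formulation of a mass gap of size at least $m/\ell$. The third says that the field itself is massive: the kernel $-\beta\log|x|$ of the free field has been replaced by $\mathcal G$.

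The mixture is used only to prove the next proposition. If $I$ is a family of charges, let $\rho_\Lambda^I(\boldsymbol\xi)=\rho_\Lambda(I,\boldsymbol\xi)/\rho_\Lambda(I)$, and let $\kappa^I_\Lambda$ be the corresponding truncated functions. We omit $I$ when it is empty. Let $q(A)$ be the total charge in $A$.

\begin{proposition}\label{ineq}
Let $\Lambda$ be a disc. For every $I$ and all charges $\xi,\eta,\omega$,
\begin{gather}
q_\xi q_\eta\,\kappa^I_\Lambda(\xi,\eta)\le0,\label{sign}\\
\kappa^I_\Lambda(\xi,\eta,\omega)^2\le4\,\big|\kappa^I_\Lambda(\xi,\eta)\,\kappa^I_\Lambda(\eta,\omega)\,\kappa^I_\Lambda(\xi,\omega)\big|.\label{tri}
\end{gather}
Moreover, for $F,G,A,B$ as in Theorem \ref{main},
\begin{equation}\label{cov}
|\Cov_\Lambda(F,G)|\le-4\,\|F\|_\infty\|G\|_\infty\Cov_\Lambda\big(q(A),q(B)\big).
\end{equation}
\end{proposition}

Section \ref{s3} gathers a priori estimates and proves Proposition \ref{limit}. In Section \ref{s4} we construct the mixture and deduce Proposition \ref{ineq}. Section \ref{s5} is devoted to the hierarchy. Theorem \ref{main} is proved in Section \ref{s6}, and Theorem \ref{field} in Section \ref{s7}.

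A neutral family of $n$ charges has a weight which is homogeneous of degree $-\beta n/2$. Dilation by $\ell$ therefore maps the gas with activity $1$ to the gas with activity $z$. \emph{From now on $z=\ell=1$.}

\section{Properties of the gas in finite volume}\label{s3}

If the positive charges are at $x_1,\dots,x_n$ and the negative ones at $y_1,\dots,y_n$, Cauchy's identity gives
\begin{equation}\label{cauchy}
W=\Big|\det\frac1{x_i-y_j}\Big|^\beta\le(n!)^{(\beta-1)_+}\sum_{\sigma\in\mathfrak S_n}\prod_i|x_i-y_{\sigma(i)}|^{-\beta}.
\end{equation}
Hence the term of $Z_\Lambda(\boldsymbol\xi)$ with $n$ positive charges in total is at most $C(\Lambda,\boldsymbol\xi)^n(n!)^{(\beta-1)_+-1}$. As $\beta<2$, the series converges.

\subsection{Monotonicity and Gaussian domination}

Let $\gamma$ be a smooth compactly supported density, or a finite combination of uniform measures on circles. Assume that its mass is an integer. We define $Z_\Lambda[\gamma]$ as $Z_\Lambda$, with the weight
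\[
1_{\{\gamma(\C)+\sum q_i=0\}}\ e^{\beta\sum q_iU^\gamma(x_i)}\prod_{i<j}|x_i-x_j|^{\beta q_iq_j}.
\]

\begin{lemma}\label{gauss}
If $\Lambda\subset\Lambda'$, then $\rho_\Lambda\le\rho_{\Lambda'}$. Moreover $Z_\Lambda[\gamma]\le e^{\beta\En(\gamma)/2}Z_\Lambda$.
\end{lemma}

\noindent{\bf Proof.} We follow \cite{Gi,FP}. Replace $|x-y|$ by $d_\varepsilon(x,y)=(|x-y|^2+\varepsilon^2)^{1/2}$ in $W$, $U^\gamma$ and $\En$. Each term of each series then converges to the original one as $\varepsilon\to0$. Indeed, by the triangle inequality, removing the closest pair of opposite charges from a family with $n$ pairs gives
\[
W_\varepsilon\le4^{\beta n}\,d_\varepsilon(\text{pair})^{-\beta}\,W_\varepsilon(\text{rest}).
\]
Iterating, we get \eqref{cauchy} with a different constant, which provides the domination.

Let $\phi$ be a centered Gaussian field with $\E(\phi(x)-\phi(y))^2=\beta\log(1+|x-y|^2/\varepsilon^2)$. Let $\Phi=\phi+\theta$, with $\theta$ independent and uniform on $[0,2\pi)$. For $\gamma$ of integer mass,
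\[
\E e^{i\Phi(\gamma)}=1_{\{\gamma(\C)=0\}}e^{-\beta\En_\varepsilon(\gamma)/2}.
\]
With $\zeta=\varepsilon^{-\beta/2}$ and $\Phi(\boldsymbol\xi)=\sum q_j\Phi(x_j)$, the regularized $Z_\Lambda(\boldsymbol\xi)$ is thus equal to $\zeta^k\,\E[\cos\Phi(\boldsymbol\xi)\exp(2\zeta\int_\Lambda\cos\Phi)]$.

Two independent copies of $\Phi$ can be written, modulo $2\pi$, as $u-v$ and $u+v$ with $u,v$ i.i.d. The regularized $Z_{\Lambda'}(\boldsymbol\xi)Z_\Lambda-Z_\Lambda(\boldsymbol\xi)Z_{\Lambda'}$ is then
\[
2\zeta^k\,\E\Big[\sin u(\boldsymbol\xi)\sin v(\boldsymbol\xi)\exp\Big(2\zeta\int(1_\Lambda+1_{\Lambda'})\cos u\cos v+2\zeta\int_{\Lambda'\setminus\Lambda}\sin u\sin v\Big)\Big].
\]
Each order of the expansion of the exponential is an integral of squares. We let $\varepsilon\to0$ order by order and sum, which proves the first claim.

Next let $M=\zeta\int_\Lambda e^{i\Phi}$ and $c_n=\E|M|^{2n}/(n!)^2$. The term of the regularized $e^{-\beta\En(\gamma)/2}Z_\Lambda[\gamma]$ with $n$ positive and $n'$ negative charges is
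\[
\frac{\E[e^{i\Phi(\gamma)}M^n\bar M^{n'}]}{n!\,n'!}\le\sqrt{c_nc_{n'}}\le\frac{c_n+c_{n'}}2 .
\]
It vanishes unless $n'-n=\gamma(\C)$. As $\varepsilon\to0$, the $c_n$ converge to the terms of $Z_\Lambda$, and the second claim follows.\qed

\medskip
Taking $\gamma=t\Delta f/(2\pi\beta)$ and letting $t\to0$, we get for $f\in C_c^\infty(\C)$
\begin{equation}\label{var}
\Var_\Lambda\Big(\sum q_if(x_i)\Big)\le\frac1{2\pi\beta}\int|\nabla f|^2 .
\end{equation}

\subsection{Estimates on close pairs}

Let $N(B)$ be the number of charges in $B$, and fix $\delta=(2-\beta)/4$.

\begin{lemma}\label{local}
For every disc $B$ and every $t>0$,
\[
\sup_{\Lambda\supset B}\E_\Lambda\Big[e^{tN(B)}\Big(1+\sum_{x_i\ne x_j\in B}|x_i-x_j|^{-\delta}\Big)\Big]<\infty .
\]
\end{lemma}

\noindent{\bf Proof.} We use Onsager's smearing and nearest neighbour graphs, as in \cite{GP}. The configuration in $B$ has density $Z_{\Lambda\setminus B}(\boldsymbol\xi)/Z_\Lambda$ with respect to $\sum_kd\boldsymbol\xi/k!$. Let $r_i$ be half the distance from $x_i$ to the union of $\partial B$ and the other points of $\boldsymbol\xi$. Let $\gamma$ be obtained by spreading each $q_i$ on the circle of radius $r_i$ around $x_i$. By Newton's theorem and Lemma \ref{gauss},
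\[
Z_{\Lambda\setminus B}(\boldsymbol\xi)=Z_{\Lambda\setminus B}[\gamma]\prod_{i<j}|x_i-x_j|^{\beta q_iq_j}\le Z_\Lambda\prod_ir_i^{-\beta/2}.
\]
The sum in the statement is at most $C^k\prod r_i^{-\delta}$. It is therefore enough to bound $\int_{B^k}\prod r_i^{-\alpha}$ for $\alpha=\beta/2+\delta<1$.

Take $\alpha'\in(\alpha,1)$, and link each point to its nearest neighbour or to $\partial B$. There are at most $k^k$ such graphs, and almost everywhere their cycles have length two. We integrate starting from the leaves. Since $|x-y|^{-2\alpha'}$ and $\operatorname{dist}(x,\partial B)^{-\alpha'}$ are integrable, we find $\int\prod r_i^{-\alpha'}\le C^kk^k$. By H\"older's inequality, $\int\prod r_i^{-\alpha}\le C^kk^{k\alpha/\alpha'}$, which is summable against $C^k/k!$.\qed

\medskip\noindent{\bf Proof of Proposition \ref{limit}.}
By Lemma \ref{gauss}, the limit $\rho$ is the supremum of the $\rho_\Lambda$ over all bounded sets. It therefore has the stated invariances, and $\varrho>0$. By Lemma \ref{local}, $\sum_k\frac{t^k}{k!}\int_{B^k}\rho<\infty$ for all $t$ and $B$. If $F$ depends on the configuration in $B$, inclusion--exclusion gives
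\[
\E_\Lambda F=\sum_k\frac1{k!}\int_{B^k}F^\flat\rho_\Lambda,\qquad F^\flat(\boldsymbol\xi)=\sum_{J\subset\{1,\dots,k\}}(-1)^{k-|J|}F(\boldsymbol\xi_J).
\]
As $|F^\flat|\le2^k\|F\|_\infty$, the convergence in total variation follows.\qed

\section{Approximation by a determinantal gas with conductors}\label{s4}

A polynomial is \emph{stable} if it does not vanish when all its variables have positive imaginary part. We use the following facts, see \cite{BBL,Br,Wa}.
\begin{itemize}
\item[(S1)] The following operations turn a stable polynomial into one which is stable or zero: differentiating, giving a real value to a variable, multiplying a variable by a positive number, and taking limits with bounded degree. Hence so does extracting the coefficient of a power of one variable.
\item[(S2)] If $A+Bt_1+Ct_2+Dt_1t_2$ is real, and stable or zero, then $BC\ge AD$.
\item[(S3)] If a random subset $S$ of a finite set has a stable generating polynomial, then increasing functions of $S$ which depend on disjoint sets of coordinates are non-positively correlated \cite[Theorem 4.9]{BBL}.
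\end{itemize}

Fix distinct points $u_1,\dots,u_n$ and $0\le N\le n$. For $S\subset\{1,\dots,n\}$ write $\Delta_S=\prod_{i<j\in S}|u_i-u_j|$ and $s^S=\prod_{i\in S}s_i$. The first two subsections establish the following auxiliary statement.

\begin{proposition}\label{stable}
The polynomial $H(s)=\sum_{|S|=N}\Delta_S^\beta\,s^S$ is stable.
\end{proposition}

\subsection{Adding conductors}

Let $D_1,\dots,D_J$, $J\ge1$, be disjoint closed discs with centers $a_j$, which contain none of the $u_i$. Let $\mathcal N$ be the space of signed measures on $\bigcup\partial D_j$ which have a smooth density and mass zero on each circle. For $c\in\R^n$, put $U_c=\sum c_i\log|\cdot-u_i|$ and
\[
Q(c)=\sup_{\nu\in\mathcal N}\Big\{2\int U_c\,d\nu-\En(\nu)\Big\}.
\]

\begin{lemma}\label{cond}
$Q$ is a quadratic form, and $\sum_{|S|=N}\Delta_S^2\,e^{Q(1_S)}s^S$ is stable.
\end{lemma}

\noindent{\bf Proof.} $\bullet$ We first put $M$ particles on each circle. Let $\sigma_j$ be the uniform probability on $\partial D_j$, and
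\[
d\lambda(u)=\sum_is_i\prod_j|u_i-a_j|^{-2M}\,\delta_{u_i}+\sum_jt_j\prod_{j'\ne j}|u-a_{j'}|^{-2M}\,d\sigma_j(u).
\]
With $L=N+JM$, Andr\'eief's identity reads
\[
\det\Big[\int u^k\bar u^{k'}d\lambda\Big]_{0\le k,k'<L}=\frac1{L!}\int\prod_{i<j}|v_i-v_j|^2\,d\lambda^{\otimes L}(v).
\]
When all the $s_i,t_j$ are in the upper half-plane, the imaginary part of the matrix is positive definite. So this polynomial is stable. By Newton's theorem, its coefficient of $\prod t_j^M$ is a positive multiple of $\sum_{|S|=N}\Delta_S^2\,s^S\,\E e^{Y_S}$, where
\[
Y_S=-\sum_{j\ne j'}\En(\nu_j,\nu_{j'})+2\sum_j\int U_{1_S}\,d\nu_j .
\]
Here the $\nu_j+M\sigma_j$ are the counting measures of independent circular unitary ensembles of size $M$ on the circles. By (S1), it remains to show that $\E e^{Y_S}$ converges to $e^{Q(1_S)}$ times a positive constant independent of $S$.

$\bullet$ Let $(\nu^\alpha)$ be the family of the measures $\sqrt{2k}\cos(k\theta)\,d\sigma_j$ and $\sqrt{2k}\sin(k\theta)\,d\sigma_j$, for $k\ge1$ and $j\le J$. On each circle they are orthonormal for $2\En$. We write their Gram matrix for $2\En$ as $\mathrm{Id}+K$, and we set $b_\alpha=2\int U_c\,d\nu^\alpha$. By analyticity, the entries of $K$ and $b$ decay exponentially in the frequencies. In particular $K$ is trace class.

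The operator $\mathrm{Id}+K$ is non-negative. An element of its kernel decays exponentially, so it defines a measure of $\mathcal N$ with zero energy, and it vanishes. Hence $\mathrm{Id}+K\ge c_0$ for some $c_0\in(0,1)$, and
\[
Q(c)=\tfrac12\langle b,(\mathrm{Id}+K)^{-1}b\rangle .
\]

Take $c=1_S$, and let $X_\alpha$ be the Fourier coefficients of $\sum\nu_j$ on the $\nu^\alpha$. Then $Y_S=-\frac12\langle X,KX\rangle+\langle b,X\rangle$. We use the strong Szeg\H o theorem, together with the monotonicity in $M$ of Toeplitz determinants whose symbol has geometric mean one \cite[Chapters 2 and 6]{Si}. It states that for finitely supported real $y$,
\begin{equation}\label{szego}
\E e^{\langle y,X\rangle}\ \text{ increases to }\ e^{|y|^2/2}\quad\text{as }M\to\infty .
\end{equation}
Thus $\E X_\alpha^2\le1$, and $X$ converges to a standard Gaussian sequence $\Gamma$ in finite-dimensional distributions. As the entries of $K$ and $b$ are summable, $Y_S$ converges in law to $-\frac12\langle\Gamma,K\Gamma\rangle+\langle b,\Gamma\rangle$.

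$\bullet$ We check uniform integrability. Take $r>1$ with $r(1-c_0)<1$. Truncate $K$ and $b$ to finitely many coordinates, and let $K_-$ be the negative part of the truncated matrix. Then $0\le K_-\le1-c_0$, and its trace is at most the trace norm of $K$. We write $e^{r\langle X,K_-X\rangle/2}$ as a Gaussian average of exponentials of linear forms, and apply \eqref{szego}. This gives
\[
\E e^{r\langle X,K_-X\rangle/2+r\langle b,X\rangle}\le\det(\mathrm{Id}-rK_-)^{-1/2}\exp\Big(\frac{r^2|b|^2}{2(1-r(1-c_0))}\Big).
\]
The bound is uniform in $M$ and in the truncation. By Fatou's lemma, $\sup_M\E e^{rY_S}<\infty$. Therefore $\E e^{Y_S}\to\det(\mathrm{Id}+K)^{-1/2}e^{Q(1_S)}$.\qed

\subsection{The limit of a fine mixture}

\begin{lemma}\label{hom}
Let $\tau\in(0,1)$. There are a sequence of families of discs, with forms $Q_k$, and numbers $A_k$, such that for all $c$ with $\sum c_i=0$
\[
Q_k(c)-A_k\sum_ic_i^2\longrightarrow-\tau\sum_{i\ne j}c_ic_j\log|u_i-u_j| .
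\]
\end{lemma}

\noindent{\bf Proof.} For $r$ small, let
\[
\Omega=\{|x|<1/r,\ \min_i|x-u_i|>r\},\qquad \tilde U=\sum c_i\log\max(|\cdot-u_i|,r).
\]
Then $\tilde U=U_c$ on $\Omega$, $\int_{\C\setminus\Omega}|\nabla\tilde U|^2=O(r^2)$, and
\begin{equation}\label{tildeU}
\frac1{2\pi}\int|\nabla\tilde U|^2=-\sum_{i\ne j}c_ic_j\log|u_i-u_j|+\log\frac1r\sum c_i^2 .
\end{equation}
By Vitali's theorem, we can choose finitely many disjoint closed discs $B_j\subset\Omega$, with centers $a_j$ and radii $R_j\le\epsilon$, which cover $\Omega$ up to an area $\epsilon$. Let $p=\tau/(2-\tau)$, and let $D_j$ be the disc with center $a_j$ and radius $\sqrt p\,R_j$. With $g_j=\nabla U_c(a_j)$,
\[
\Sigma:=\sum_j|B_j||g_j|^2\longrightarrow\int_\Omega|\nabla\tilde U|^2\quad\text{as }\epsilon\to0.
\]
We bound $Q$ with the trial fields of \cite{HS}.

$\bullet$ \emph{Upper bound.} Let $\vartheta(t)$ be equal to $1$ for $t\le\sqrt p$, to $\frac p{1-p}(t^{-2}-1)$ for $\sqrt p\le t\le1$, and to $0$ for $t\ge1$. Set
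\[
\chi_j=(U_c-U_c(a_j))\,\vartheta(|\cdot-a_j|/R_j),\qquad\psi=\tau\tilde U+(1-\tau)\sum_j\chi_j .
\]
The function $\psi-U_c$ is constant on each $D_j$. So for $\nu\in\mathcal N$,
\[
2\int U_c\,d\nu-\En(\nu)=-\frac1{2\pi}\int\big(2\nabla\psi\cdot\nabla U^\nu+|\nabla U^\nu|^2\big)\le\frac1{2\pi}\int|\nabla\psi|^2 .
\]
Since $\tilde U$ is harmonic in $B_j$, $\int\nabla\tilde U\cdot\nabla\chi_j=0$. Replacing $U_c$ by its linearization and integrating in polar coordinates, we get
\[
\int|\nabla\chi_j|^2=\frac{2p}{1-p}\,|B_j|\,\big(|g_j|^2+O(\epsilon)\big).
\]
As $\frac{2p}{1-p}=\frac\tau{1-\tau}$, we conclude that $Q(c)\le\frac\tau{2\pi}\int|\nabla\tilde U|^2+o(1)$ when $\epsilon\to0$.

$\bullet$ \emph{Lower bound.} Let $V$ be the vector field which vanishes outside $\bigcup B_j$ and which, on $B_j$, is the gradient of
\[
g_j\cdot(x-a_j)\Big(1+\frac{R_j^2}{\max(|x-a_j|^2,\,pR_j^2)}\Big).
\]
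Its normal component vanishes on $\partial B_j$. Its divergence is carried by the circles $\partial D_j$, with density $-\frac2p\,g_j\cdot\mathbf n$ for the arc length, where $\mathbf n$ is the outer normal. An integration by parts gives $\int|V|^2=2(1+1/p)\Sigma=4\Sigma/\tau$.

Take $\nu=-\frac\tau{4\pi}\dv V\in\mathcal N$. The mean value property yields $\int U_c\,d\nu=\frac\tau{2\pi}\Sigma$. Moreover $\En(\nu)=-\frac\tau{4\pi}\int\nabla U^\nu\cdot V$, so that by the Cauchy--Schwarz inequality
\[
\En(\nu)\le\frac{\tau^2}{8\pi}\int|V|^2=\frac\tau{2\pi}\Sigma .
\]
Hence $Q(c)\ge\frac\tau{2\pi}\Sigma$.

We conclude with \eqref{tildeU}, letting $\epsilon$ and then $r$ go to zero. The discs do not depend on $c$.\qed

\medskip\noindent{\bf Proof of Proposition \ref{stable}.}
Take $\tau=1-\beta/2$ and $c_S=1_S-N/n$. Adding an affine function of $1_S$ in the exponent only multiplies the variables by positive numbers. By Lemma \ref{cond}, $\sum\Delta_S^2e^{Q_k(c_S)}s^S$ is therefore stable. The norm of $c_S$ does not depend on $S$. For $c=c_S$, the limit in Lemma \ref{hom} is $-2\tau\log\Delta_S$ plus an affine function of $1_S$. We conclude by (S1), as $2-2\tau=\beta$.\qed

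\subsection{Proof of Proposition \ref{ineq}}

Let $\xi_i=(u_i,q_i)$, $i\le n$, be charges, and let $N$ be the number of negative ones. To a subset $J$ we associate the set $S$ of the positive indices in $J$ and the negative indices outside $J$. Then $\boldsymbol\xi_J$ is neutral if and only if $|S|=N$. In this case, since $q_i1_J(i)=1_S(i)-1_{\{q_i=-1\}}$,
\[
W(\boldsymbol\xi_J)=c\,\Delta_S^\beta\prod_{i\in S}w_i
\]
with positive constants $c,w_i$. We substitute in $H$ the values $s_i=w_it_i$ if $q_i=1$ and $s_i=-w_i/t_i$ if $q_i=-1$. This shows that
\begin{equation}\label{P}
\sum_JW(\boldsymbol\xi_J)\prod_{i\in J}q_it_i\quad\text{is stable.}
\end{equation}

We now discretize the gas. To a fixed family $\boldsymbol\xi$ we add $M$ positive and $M$ negative sites, independent and uniform in $\Lambda$. For these sites we give to $q_it_i$ the value $|\Lambda|/M$. In the resulting discrete partition functions, the terms with given numbers of charges are multiples of $U$-statistics. They converge in $L^1$ to the terms of $Z_\Lambda(\boldsymbol\xi_J)$, and their expectations are bounded by these terms. So the discrete partition functions converge in $L^1$, hence almost surely along a subsequence. By (S1),
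\[
\sum_J\rho_\Lambda(\boldsymbol\xi_J)\prod_{i\in J}q_it_i
\]
is stable. Differentiating, we see that the same holds for $\rho^I_\Lambda$.

Consider this polynomial for three charges. Write $\kappa_J$ for the truncated function of $\boldsymbol\xi_J$ multiplied by $\prod_{i\in J}q_i$, with $\kappa_3=q_3\rho^I_\Lambda(\xi_3)$. Give to $t_3$ a real value $t$, and set $u=1+\kappa_3t$. After expansion, (S2) reads
\[
-\kappa_{12}\,u^2-\kappa_{123}\,ut+\kappa_{13}\kappa_{23}\,t^2\ge0 .
\]
By homogeneity and continuity, this holds for all $(u,t)\in\R^2$. Taking $t=0$ gives \eqref{sign}, and the discriminant gives \eqref{tri}. (This discriminant is Cayley's hyperdeterminant, compare \cite{HoS}.)

For \eqref{cov} we use an argument of Newman \cite{N}. Assume that $|F|,|G|\le1$. In the discrete gas, the set $S$ has a stable generating polynomial. Adding a site of $A$ to $S$ increases $q(A)$ by one. So $2q(A)\pm F$ and $2q(B)\pm G$ are increasing functions of $S$. By (S3),
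\[
\Cov(2q(A)+F,\,2q(B)+G)+\Cov(2q(A)-F,\,2q(B)-G)\le0,
\]
that is, $\Cov(F,G)\le-4\Cov(q(A),q(B))$. The same holds with $-F$. We let $M\to\infty$ as above.\qed

\section{The screening cloud and the balance of forces}\label{s5}

\subsection{First properties of the cloud}

By \eqref{sign}, the radial functions $h_{+-}$ and $h_{++}$ are non-negative. Neutrality of the gas and \eqref{sign} give, for $\xi$ in $\Lambda$,
\begin{equation}\label{mass}
\int_{\Lambda\times\{\pm1\}}|\kappa^I_\Lambda(\xi,\omega)|\,d\omega=\rho^I_\Lambda(\xi).
\end{equation}
We set
\[
s=\sqrt h,\qquad \bar s=\sqrt{\varrho^2+h},\qquad T(r)=\int_{|w|>r}h(w)\,dw.
\]
For charges located at $x$ and $y$, monotonicity in $\Lambda$ implies $|\kappa_\Lambda(\xi,\eta)|\le\bar s(x-y)^2$.

\begin{lemma}\label{cloud}
We have $\int h=\varrho$, $\int|x|^2h\le1/(\pi\beta)$ and $\int_{|x|<1}\bar s(x)/|x|\,dx<\infty$.
\end{lemma}

\noindent{\bf Proof.} By \eqref{mass} and Fatou's lemma, $\int h\le\varrho$. In infinite volume, \eqref{var} reads
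\[
\iint(f(x)-f(y))^2h(x-y)\,dx\,dy+2\Big(\varrho-\int h\Big)\int f^2\le\frac1{2\pi\beta}\int|\nabla f|^2 .
\]
Replace $f$ by $f(\cdot/L)$, which does not change the right-hand side, and let $L\to\infty$. The second term forces $\int h=\varrho$. The lower limit of the first term is at least $\frac12\int|x|^2h\int|\nabla f|^2$, which gives the second claim.

Finally, Lemma \ref{local} and translation invariance give $\int_{|x|<1}\bar s^2|x|^{-\delta}<\infty$. The last claim follows by the Cauchy--Schwarz inequality.\qed

\subsection{The hierarchy}

Let $e(y)=y/|y|^2$. In what follows $\eta=(y,q)$, and $\omega$ has position $w$. For $\beta\ge1$ the force between two opposite charges is not integrable, so some care is needed.

\begin{lemma}\label{bbgky}
Let $\Lambda$ be a disc and $\boldsymbol\xi$ a family of at most two charges. Let $v$ be a smooth vector field whose support is compact in the interior of $\Lambda$ and avoids $\boldsymbol\xi$. Then, for $q=\pm1$,
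\begin{align*}
-\int\rho_\Lambda(\boldsymbol\xi,\eta)\dv v(y)\,dy={}&\beta q\sum_iq_i\int v(y)\cdot e(y-x_i)\,\rho_\Lambda(\boldsymbol\xi,\eta)\,dy\\
&+\beta q\lim_{\varepsilon\to0}\iint_{w\in\Lambda,\ |y-w|>\varepsilon}v(y)\cdot e(y-w)\,q_\omega\,\rho_\Lambda(\boldsymbol\xi,\eta,\omega)\,d\omega\,dy .
\end{align*}
\end{lemma}

\noindent{\bf Proof.} Fix $n$ further charges $\omega_j$, and consider $W=W(\boldsymbol\xi,\eta,\omega_1,\dots,\omega_n)$ as a function of $y$. Near $w_j$ it is of the form $|y-w_j|^{\pm\beta}f_j(y)$ with $f_j$ smooth. If we integrate by parts outside small discs around the $w_j$, the boundary terms are $O(\varepsilon^{2-\beta})$. Hence
\[
-\int W\dv v=\beta q\sum_iq_i\int v\cdot e(y-x_i)\,W+\beta q\sum_jq_{\omega_j}\lim_{\varepsilon\to0}\mathcal I_{j,\varepsilon},
\]
where $\mathcal I_{j,\varepsilon}=\int_{|y-w_j|>\varepsilon}v\cdot e(y-w_j)\,W\,dy$. We have to exchange this limit with the integration over the $\omega_j$ and the sum over $n$.

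Let $d_j$ be the minimum of $1$ and of the distances from $w_j$ to the other points of $\boldsymbol\xi$ and $\boldsymbol\omega$. On the disc $|y-w_j|\le d_j/(2n+4)$ we have $|\nabla\log f_j|\le Cn/d_j$. On this disc we pair $y$ with $2w_j-y$ and use that $e$ is odd. Outside it we bound $e$ by its modulus. With $\Lambda'$ the $1$-neighbourhood of $\Lambda$, we obtain
\[
\sup_\varepsilon|\mathcal I_{j,\varepsilon}|\le Cn\int_{\Lambda'}\frac{W\,dy}{\max(|y-w_j|,d_j)}\le Cn\int_{\Lambda'}W\Big(1+\sum_{w'}\frac1{\max(|y-w_j|,|w_j-w'|)}\Big)dy,
\]
where $w'$ runs over the other points.

Now bound $W$ by \eqref{cauchy}. In each matching, $w_j$ is matched with at most one of $y$ and $w'$. We bound the maximum from below by the distance to one with which it is not matched. The resulting graph is a union of disjoint edges and of one path with three edges. Each edge carries a locally integrable power of its length. The integral is thus at most $C^n$. (If the path contains both fixed points, we use that a convolution of such truncated powers is bounded away from the origin.) Compared with the series $Z_\Lambda(\boldsymbol\xi)$, we have lost only a factor $C^n$, and dominated convergence applies.\qed

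\medskip
We next truncate this identity and pass to infinite volume. Let $\xi$ have position $x$, and let $I$ be empty or consist of one charge $\xi_0=(x_0,q_0)$. Define
\begin{gather*}
E^I(y)=q_\xi\,\rho^I(\xi)\,e(y-x)+\int e(y-w)\,q_\omega\,\kappa^I(\xi,\omega)\,d\omega,\\
R^I(\eta)=\int e(y-w)\,q_\omega\,\kappa^I(\xi,\eta,\omega)\,d\omega .
\end{gather*}
We also put $\bar E^I=0$ if $I$ is empty, and otherwise
\[
\bar E^I(y)=q_0\,e(y-x_0)+\rho(\xi_0)^{-1}\int e(y-w)\,q_\omega\,\kappa(\xi_0,\omega)\,d\omega.
\]
For $I=\{\xi_0\}$ we have, in finite and in infinite volume,
\begin{equation}\label{palm}
\kappa^I(\eta,\omega)=\kappa(\eta,\omega)+\frac{\kappa(\xi_0,\eta,\omega)}{\rho(\xi_0)}-\frac{\kappa(\xi_0,\eta)\kappa(\xi_0,\omega)}{\rho(\xi_0)^2}.
\end{equation}
Together with \eqref{tri}, this gives
\begin{equation}\label{palm2}
|\kappa^I(\eta,\omega)|^{1/2}\le|\kappa(\eta,\omega)|^{1/2}+\rho(\xi_0)^{-1}|\kappa(\xi_0,\eta)\kappa(\xi_0,\omega)|^{1/2}.
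\end{equation}

\begin{lemma}\label{ward}
Let $v$ be a smooth vector field with compact support avoiding $x$. If $I=\{\xi_0\}$, assume moreover that the support avoids $x_0$, that $h(x-x_0)<\infty$, and that $h(\cdot-x)$ and $h(\cdot-x_0)$ are essentially bounded on the support. Then, for $q=\pm1$,
\begin{multline}\label{wardeq}
-\int\kappa^I(\xi,\eta)\dv v\,dy\\
=\beta q\int v\cdot\Big[\rho^I(\eta)E^I(y)+\kappa^I(\xi,\eta)\big(q_\xi e(y-x)+\bar E^I(y)\big)+R^I(\eta)\Big]dy .
\end{multline}
\end{lemma}

\noindent{\bf Proof.} Write Lemma \ref{bbgky} for $(I,\xi)$, subtract $\rho^I_\Lambda(\xi)$ times the identity for $I$, and divide by $\rho_\Lambda(I)$. We use the relation
\[
\rho^I(\xi,\eta,\omega)-\rho^I(\xi)\rho^I(\eta,\omega)=\kappa^I(\xi,\eta,\omega)+\kappa^I(\xi,\eta)\rho^I(\omega)+\kappa^I(\xi,\omega)\rho^I(\eta)
\]
in finite volume, and the fact that $\rho_\Lambda(\omega)$ does not depend on $q_\omega$. This gives \eqref{wardeq} in $\Lambda$, with principal values. It remains to justify the limits $\varepsilon\to0$ and $\Lambda\uparrow\C$.

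$\bullet$ Consider first a bounded region $|w|\le L$. If $I$ is empty, \eqref{tri} bounds the integrand of $R_\Lambda$ by
\[
2\,\bar s(y-x)\,\bar s(w-x)\,\bar s(y-w)/|y-w|.
\]
This is integrable on bounded sets by Young's inequality, since $\bar s\in L^2_{\rm loc}$ and $\bar s/|\cdot|\in L^1_{\rm loc}$.

If $I=\{\xi_0\}$, then $\kappa_\Lambda^I(\xi,\eta)$ is bounded on the support of $v$, by \eqref{palm2}. The integrand of $R^I_\Lambda$ is then at most
\[
C\,\big(\bar s(w-x)+\bar s(w-x_0)\big)\big(\bar s(y-w)+\bar s(w-x_0)\big)/|y-w|,
\]
which is integrable, as one sees by integrating in $y$ first.

In both cases, each of the other double integrals involves a bounded function of $y$, the kernel $e(y-w)$, and a function of $w$ which is dominated in $L^1_{\rm loc}$. So dominated convergence applies.

$\bullet$ On $|w|>L$, with $L$ large, we have $|e(y-w)|\le2/L$. By \eqref{mass}, \eqref{tri} and the Cauchy--Schwarz inequality in $\omega$, this region contributes $O(1/L)$, uniformly in $\Lambda$.\qed

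\medskip
Take $I=\emptyset$ and $\xi=(0,1)$. By Newton's theorem and $\int h=\varrho$, we have $E(y)=T(|y|)\,e(y)$. Multiplying \eqref{wardeq} by $q$ and summing over $q$, we get for $v$ supported away from the origin
\begin{equation}\label{key}
\int h\dv v=\beta\int v\cdot\Big[\big(2\varrho\,T(|y|)+h_{+-}-h_{++}\big)\,e+\mathcal R\Big]dy ,
\end{equation}
where $\mathcal R(y)=\sum_qR((y,q))$. By \eqref{tri},
\begin{equation}\label{R}
|\mathcal R|\le8\,s\cdot\Big(s*\frac s{|\cdot|}\Big).
\end{equation}
Identity \eqref{key} controls the mass $T$ of the cloud beyond a given distance by quantities which involve the density of the cloud at that distance. This is the source of the exponential decay.

\section{Proof of Theorem \ref{main}}\label{s6}

For $a\in(0,1]$ and $L\in[0,\infty]$, let
\[
\vartheta_L(r)=\frac{Lr}{L+r},\qquad g(r)=(1+r)^2e^{a\vartheta_L(r)},\qquad \mathcal M_L=\int h(y)\,g(|y|)\,dy,
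\]
with $\vartheta_0=0$ and $\vartheta_\infty(r)=r$. By Lemma \ref{cloud}, $\mathcal M_L$ is finite and continuous in $L\in[0,\infty)$. The number $\mathcal M_0>0$ does not depend on $a$. In this section, $C$ depends only on $\beta$.

\begin{lemma}\label{cubic}
We have $\int g(|y|)\,|\mathcal R(y)|\,dy\le C\mathcal M_L(1+\mathcal M_L^{1/2})$.
\end{lemma}

\noindent{\bf Proof.} Let $\sigma(y)=e^{a\vartheta_L(|y|)/2}s(y)$, so that $\|(1+|\cdot|)\sigma\|_2^2=\mathcal M_L$. The function $\vartheta_L$ is non-decreasing and subadditive, and
\[
\frac{1+|y|}{|y-w|}\le\frac{1+|w|}{|y-w|}+1.
\]
By \eqref{R} and Young's inequality, the integral is therefore at most
\[
8\iint(1+|y|)\,\sigma(y)\sigma(w)\sigma(y-w)\Big(\frac{1+|w|}{|y-w|}+1\Big)dw\,dy\le8\mathcal M_L\Big\|\frac\sigma{|\cdot|}\Big\|_1+8\mathcal M_L^{1/2}\|\sigma\|_{4/3}^2 .
\]
H\"older's inequality gives $\|\sigma\|_{4/3}\le\mathcal M_L^{1/2}\|(1+|\cdot|)^{-1}\|_4$. Using Lemma \ref{cloud} on the unit disc and the Cauchy--Schwarz inequality outside it, we also have $\|\sigma/|\cdot|\|_1\le C(1+\mathcal M_L^{1/2})$.\qed

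\begin{lemma}\label{expmom}
If $a$ is small enough, then $\mathcal M_\infty<\infty$.
\end{lemma}

\noindent{\bf Proof.} Let $\psi\in C_c^\infty((0,\infty))$ be non-negative, and let $\Psi(r)=\int_0^r\psi$. We apply \eqref{key} with $v(y)=\psi(|y|)y/|y|$. By Fubini's theorem, $\int T\,v\cdot e=2\pi\int h\,\Psi(|y|)\,dy$. Hence
\begin{equation}\label{test}
4\pi\beta\varrho\int h\,\Psi\le\int h\,\Big(\psi'+(1+\beta)\frac\psi{|y|}\Big)+\beta\int\psi\,|\mathcal R| .
\end{equation}
Multiplying $\psi$ by a non-increasing cutoff does not increase $\psi$ or the positive part of $\psi'$. So \eqref{test}, with $\psi'$ replaced by its positive part, extends by monotone convergence to functions $\psi$ with unbounded support.

Fix a smooth non-decreasing $\chi$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $L<\infty$, take $\psi(r)=\chi(r-1/a)\,g'(r)$. For $r\ge1/a$ we have $0\le g'\le3ag$. Since $\log g$ is concave, also $g''\le9a^2g$. Thus $\psi+(\psi')_+\le Cag$. With $r_1=1+1/a$, we have moreover
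\[
g(r)\le\Psi(r)+g(\min(r,r_1))\le\Psi(r)+e^2(1+r)^2 .
\]
We deduce from \eqref{test} and Lemma \ref{cubic} that, for all $L<\infty$,
\[
\mathcal M_L\le e^2\mathcal M_0+Ca\,\mathcal M_L\big(1+\mathcal M_L^{1/2}\big).
\]
Choose $a$ so that $Ca(1+(2e^2\mathcal M_0)^{1/2})<1/2$. Then $\mathcal M_L$ cannot take the value $2e^2\mathcal M_0$. It starts below this value and is continuous in $L$, so it stays below. We let $L\to\infty$.\qed

\medskip
We can now prove the theorem. Fix $a$ as in Lemma \ref{expmom}. Then $T(r)\le Ce^{-ar}$, and
\[
\int e^{a|y|}\,\frac{T(|y|)}{|y|}\,dy=\frac{2\pi}a\int h(w)\,(e^{a|w|}-1)\,dw<\infty .
\]
By \eqref{key} and Lemma \ref{cubic} with $L=\infty$, the distributional gradient of $h$ is a function away from the origin, and $\int_{|y|>1/2}e^{a|y|}|\nabla h|<\infty$. Since $h$ is radial and integrable, it follows that
\begin{equation}\label{point}
h(y)\le Ce^{-a|y|}\quad\text{for almost all }|y|\ge1 .
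\end{equation}
With Lemma \ref{cloud}, this proves the first point.

For $B$ bounded, we let $\Lambda\uparrow\C$ in \eqref{cov} and find
\[
|\Cov(F,G)|\le8\|F\|_\infty\|G\|_\infty\int_A\int_Bh(x-y)\,dy\,dx\le8\|F\|_\infty\|G\|_\infty|A|\,T(\operatorname{dist}(A,B)).
\]
A general $G$ is a bounded almost sure limit of functions of the configuration in bounded subsets of $B$. This proves the second point, with $m=a$.\qed

\section{Asymptotic properties of the field}\label{s7}

We prove Theorem \ref{field} with $m=a/2$.

\medskip\noindent{\it Proof of the first statement.}
Let $F$ and $G$ be the sums of $f$ and $g(\cdot-u)$ over the tuples of distinct charges of the gas. They depend on the configurations in two discs $A$ and $B$ of fixed radii. For $|u|$ large the discs are disjoint, and the quantity to be estimated is $\Cov(F,G)$.

Replace $F$ and $G$ by $F1_{\{N(A)\le|u|\}}$ and $G1_{\{N(B)\le|u|\}}$. By Lemma \ref{local}, translation invariance and H\"older's inequality, the error decays faster than any exponential in $|u|$. By Theorem \ref{main}, the truncated covariance is $O(|u|^{k+k'}e^{-a|u|})$.\qed

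\medskip
For the second statement we follow Martin and Gruber \cite{MG}, who derived the Stillinger--Lovett condition under clustering assumptions. The first step is that a screened pair has no dipole moment.

\begin{lemma}\label{dipole}
For $\xi=(0,\pm1)$ and almost all $\xi_0=(x_0,q_0)$,
\[
\int q_\omega\,w\,\kappa(\xi_0,\xi,\omega)\,d\omega=-q_0\,x_0\,\kappa(\xi_0,\xi).
\]
\end{lemma}

\noindent{\bf Proof.} Let $I=\{\xi_0\}$, with $h(x_0)<\infty$. By \eqref{palm2} and \eqref{point}, $\kappa^I(\xi,\omega)$ is integrable and is $O(e^{-a|w|})$ at infinity. The field $E^I$ is the gradient of $U^\gamma$, where $\gamma$ is the finite measure
\[
\gamma=q_\xi\,\rho^I(\xi)\,\delta_0+\sum_{q_\omega}q_\omega\,\kappa^I(\xi,\omega)\,dw.
\]
Let $\chi\in C_c^\infty(\C)$ be equal to $1$ on the unit disc, and set $\chi_L=\chi(\cdot/L)$. With $\nabla^\perp=(-\partial_2,\partial_1)$, consider
\[
v_L=\nabla(y_1\chi_L)+\nabla^\perp(y_2\chi_L).
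\]
This field is supported in an annulus $L\le|y|\le CL$. It is bounded together with its divergence, which equals $\Delta(y_1\chi_L)$. Hence
\[
\int v_L\cdot E^I=-2\pi\int w_1\chi_L(w)\,d\gamma(w).
\]

We apply Lemma \ref{ward} to $v_L$, for $L$ large, and write $\rho^I(\eta)=\varrho+\kappa(\xi_0,\eta)/\varrho$. Apart from $\beta q\varrho\int v_L\cdot E^I$, every term contains one of the factors $\kappa(\xi_0,\eta)$, $\kappa^I(\xi,\eta)$ or, by \eqref{tri}, $|\kappa^I(\xi,\eta)|^{1/2}$. These are $O(e^{-aL/2})$ on the annulus.

The integrals over the annulus of the remaining factors grow at most polynomially in $L$. For $E^I$ and $\bar E^I$, this is because they are fields of finite measures. For $R^I$, we bound $|\kappa^I(\eta,\omega)|^{1/2}$ by $s(y-w)+Cs(w-x_0)$, and we use that $|\kappa^I(\xi,\cdot)|^{1/2}$ and $s$ are in $L^2$ and that $s/|\cdot|\in L^1$.

Letting $L\to\infty$, and arguing in the same way for $w_2$, we get $\int q_\omega\,w\,\kappa^I(\xi,\omega)\,d\omega=0$. We insert \eqref{palm}. Since $h$ is radial and has mass $\varrho$,
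\[
\int q_\omega\,w\,\kappa(\xi,\omega)\,d\omega=0,\qquad\int q_\omega\,w\,\kappa(\xi_0,\omega)\,d\omega=-q_0\,\varrho\,x_0 .
\]
The lemma follows.\qed

\medskip\noindent{\it Proof of the second statement.}
We take $v(y)=y$ in \eqref{key}. This is justified by radial cutoffs at $0$ and $\infty$ and dominated convergence. As $\int T(|y|)\,dy=\pi\int|x|^2h$, we find
\begin{equation}\label{SL}
2\varrho=2\pi\beta\varrho\int|x|^2h+\beta\int(h_{+-}-h_{++})+\beta\int y\cdot\mathcal R .
\end{equation}
The double integral in the last term converges absolutely, by the proof of Lemma \ref{cubic}. We translate it so that the charge $\eta$ is at the origin, and we symmetrize it under charge conjugation. After renaming the variables, Lemma \ref{dipole} gives
\begin{align*}
\int y\cdot\mathcal R&=\frac12\sum_{\xi=(0,\pm1)}\int q_0\,e(x_0)\cdot\Big(\int q_\omega\,w\,\kappa(\xi_0,\xi,\omega)\,d\omega\Big)d\xi_0\\
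&=-\frac12\sum_{\xi=(0,\pm1)}\int\kappa(\xi_0,\xi)\,d\xi_0=-\int(h_{+-}-h_{++}).
\end{align*}
So the last two terms of \eqref{SL} cancel.\qed

\medskip\noindent{\it Proof of the third statement.}
For a radial function $f\ge0$ with a finite second moment, let
\[
\mathcal Af(x)=\int f(w)\log_+\frac{|w|}{|x|}\,dw .
\]
By Newton's theorem, $\mathcal Af=U^f-(\int f)\log|\cdot|$. Hence
\[
\widehat{\mathcal Af}(k)=2\pi\,\frac{\hat f(0)-\hat f(k)}{|k|^2},\qquad \int\mathcal Af=\frac\pi2\int|w|^2f.
\]
Put $u=\mathcal Ah$ and $\mathcal G=2\beta^2\mathcal Au$. By \eqref{point}, both are non-negative, integrable, and $O(e^{-a|x|})$ for $|x|\ge1$. The second statement says exactly that $2\beta\hat u(0)=1$. Therefore
\[
\hat{\mathcal G}(k)=\frac{2\pi\beta}{|k|^2}\big(1-2\beta\hat u(k)\big).
\]

Suppose first that $\mu=\Delta f/2\pi$ with $f\in C_c^\infty(\C)$, so that $U^\mu=f$. The variance in \eqref{CL} converges to
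\[
\int2(\varrho-\hat h)\,|\hat f|^2\,\frac{dk}{(2\pi)^2}=\int\frac{|k|^2\hat u}\pi\,|\hat f|^2\,\frac{dk}{(2\pi)^2}.
\]
It follows that $\mathcal V_\Lambda(\mu)\to\int\hat{\mathcal G}\,|\hat\mu|^2dk/(2\pi)^2$, as claimed.

Such functions $\mu$ are dense for the norm $\En^{1/2}$ among the smooth compactly supported functions of integral zero. By Lemma \ref{gauss} applied to $t\mu$, we have $0\le\mathcal V_\Lambda\le\beta\En$. The limiting form satisfies the same bounds, since $0\le\hat u\le\hat u(0)$. The convergence thus extends to all $\mu$.\qed

\end{document}
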